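\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Tr}{Tr}
\numberwithin{equation}{section}

\begin{document}
\title[Weyl laws on open sets with fractal boundary]{Two-term Weyl laws for Schr\"odinger operators on open sets with fractal boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Berry conjectured that a boundary of dimension $D>n-1$ adds to Weyl's law a term of order $\la^D$, whose coefficient is a universal multiple of the size of the boundary. This is known to fail for Hausdorff measure and for Minkowski content. We prove that it holds, as a necessary and sufficient condition, when the size is measured with Brownian loops. The result applies to the Dirichlet problem on every open set of finite measure, and singular potentials are allowed. We deduce two-term Weyl laws for self-similar boundaries and hyperbolic Julia sets, and Lapidus's modified Weyl--Berry conjecture for planar domains with continuous boundary. The proof uses a stopping-time decomposition and a one-sided H\"older estimate for the Weyl remainder.
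\end{abstract}

\maketitle

\section{Introduction}
Let $\Omega\subset\R^n$, $n\ge2$, be a nonempty open set of finite measure. Let $N^0(\la)$ count, with multiplicity, the eigenvalues of the Dirichlet Laplacian that do not exceed $\la^2$. Put $c_n=(2\pi)^{-n}\omega_n$, with $\omega_n$ the volume of the unit ball. Weyl's law $N^0(\la)\sim c_n|\Omega|\la^n$ needs no regularity, as Rozenblum \cite{Roz} showed. For smooth bounded $\Omega$ the remainder is $O(\la^{n-1})$ by Seeley \cite{See}, and Ivrii \cite{Ivr} proved that
\begin{equation}\label{ivrii}
N^0(\la)=c_n|\Omega|\la^n-\tfrac14c_{n-1}|\partial\Omega|\la^{n-1}+o(\la^{n-1})
\end{equation}
if the periodic billiard trajectories form a null set. Huang, Wang and Zhang \cite{HWZ}, following Huang--Sogge \cite{HS}, showed that both results survive the addition of a critically singular potential.

Berry \cite{Ber} asked what replaces \eqref{ivrii} when $\partial\Omega$ has dimension $D\in(n-1,n)$. He conjectured that
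\begin{equation}\label{berry}
N^0(\la)=c_n|\Omega|\la^n-C_{n,D}\,\cM\,\la^D+o(\la^D),
\end{equation}
where $\cM$ is the $D$-dimensional Hausdorff measure of $\partial\Omega$. Brossard--Carmona \cite{BC} disproved this and pointed to the Minkowski dimension. Lapidus \cite{Lap91} proved that the remainder is $O(\la^D)$ when
\[
\cV(s)=|\{x\in\Omega:\dist(x,\partial\Omega)\le s\}|
\]
is $O(s^{n-D})$. His \emph{modified Weyl--Berry conjecture} asserts \eqref{berry} with the Minkowski content $\cM=\lim_{s\to0}s^{D-n}\cV(s)$. Lapidus--Pomerance showed that it is true for $n=1$ \cite{LP93} and false for $n\ge2$ \cite{LP96}. For self-similar boundaries, Lapidus \cite{Lap93} conjectured a second term equal to $\la^D$ times a constant, or times a periodic function of $\log\la$, according to the arithmetic of the scaling ratios.

Second terms have been found for special geometries, such as sets assembled from scaled copies of one domain with at most very small openings between them. See Fleckinger--Vassiliev \cite{FV}, Levitin--Vassiliev \cite{LV} and Molchanov--Vainberg \cite{MV}. For snowflakes, as far as we know, two-term asymptotics were available only for the heat equation \cite{FLV,vdB}. General remainder bounds in terms of $\cV$ are in Netrusov--Safarov \cite{NS}. Frank--Larson \cite{FL} obtained two-term asymptotics for Riesz means of positive order on Lipschitz domains.

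In this paper we determine exactly when the counting function has a second term of order $\la^D$, for an arbitrary open set of finite measure.

\subsection{Schr\"odinger operators}
We allow real potentials of the form
\begin{equation}\label{condV}
V=V_0+V_1,\qquad 0\le V_0\in L^1_{\rm loc}(\Omega),\qquad V_1\in L^1(\Omega),\quad V_1^-\in\mathcal K,
\end{equation}
where $V_1^-=\max\{0,-V_1\}$ is extended by zero and $\mathcal K$ is the Kato class of $\R^n$. The case $V_0=0$ is the class considered in \cite{HWZ}. We use only that $V_1^-$ is infinitesimally form bounded with respect to $-\Delta$; see \cite{Sim}.

Let $H=-\Delta+V_0$ be defined by the closure of the form
\[
\cE(u)=\int|\nabla u|^2+V_0|u|^2,\qquad u\in C_0^\infty(\Omega),
\]
and let $H_V=H+V_1$ be the form sum. Both have discrete spectrum. We write $N(\la)$ and $N_V(\la)$ for the number of eigenvalues $\le\la^2$ of $H$ and $H_V$.

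\subsection{The heat trace and Brownian content}
The heat kernel $p_t$ of $H$ satisfies
\begin{equation}\label{dom}
0\le p_t(x,y)\le p_t^0(x,y)=(4\pi t)^{-n/2}e^{-|x-y|^2/4t}.
\end{equation}
We define
\begin{equation}\label{defB}
B(s)=|\Omega|-(4\pi s^2)^{n/2}\Tr e^{-s^2H}=\int_\Omega\Big(1-\frac{p_{s^2}(x,x)}{p^0_{s^2}(x,x)}\Big)dx .
\end{equation}
Thus $0\le B(s)\le|\Omega|$. Let $\beta$ be the trace of the Brownian loop of duration one from $0$ to $0$, with generator $\Delta$. If $V_0=0$, then
\begin{equation}\label{loop}
B(s)=\E\,\big|\{x\in\Omega:\ x+s\beta\not\subset\Omega\}\big| .
\end{equation}
Replacing $\beta$ by the closed unit ball in \eqref{loop} gives $\cV(s)$. We therefore call $\lim_{s\to0}s^{D-n}B(s)$, when it exists, the \emph{Brownian content} of dimension $D$.

\subsection{Main results}
A positive measurable function $\varphi$ is regularly varying of index $D$ if $\varphi(\tau\la)/\varphi(\tau)\to\la^D$ as $\tau\to\infty$, for each $\la>0$. The main example is $\varphi(\la)=\la^D$.

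\begin{theorem}\label{thm1}
Let $\Omega\subset\R^n$ be open with finite measure, let $V$ satisfy \eqref{condV}, and let $\varphi$ be regularly varying of index $D\in(n-1,n]$.
\begin{enumerate}
\item[(a)] $N_V(\la)=c_n|\Omega|\la^n+O(\varphi(\la))$ as $\la\to\infty$ if and only if $B(s)=O(s^n\varphi(1/s))$ as $s\to0$.
\item[(b)] Let $M\ge0$. Then
\begin{equation}\label{main}
N_V(\la)=c_n|\Omega|\la^n-\frac{M}{(4\pi)^{n/2}\,\Gamma(1+D/2)}\,\varphi(\la)+o(\varphi(\la))
\end{equation}
if and only if $B(s)/(s^n\varphi(1/s))\to M$ as $s\to0$.
\end{enumerate}
\end{theorem}

So \eqref{berry} is correct with the Brownian content, and a second term of order $\la^D$ exists only when this content does. There is no hypothesis on $\partial\Omega$, on $\cV$, or on billiards.

We give three applications. In all of them $V\in L^1(\Omega)$ with $V^-\in\mathcal K$, so we take $V_0=0$.

Let $S_1,\dots,S_k$ be similarities with ratios $r_i\in(0,1)$ and attractor $K=\bigcup S_iK$, and define $D$ by $\sum r_i^D=1$. Suppose that there are bounded open sets $A\subset U$ such that the $S_iU$ are disjoint subsets of $U$ and
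\[
U\cap\partial A=U\cap K\ne\emptyset,\qquad A\cap S_iU=S_iA .
\]
We say that a bounded open set $\Omega$ has a \emph{self-similar boundary} if there are finitely many similarities $T_l$, with the $T_lU$ disjoint, such that $\partial\Omega=\bigcup T_lK$ and $\Omega\cap T_lU=T_lA$. The snowflakes built from Koch curves with ratios $\frac{1-r}2,r,r,\frac{1-r}2$, $0<r\le\frac13$, are examples. There $U$ is the open triangle spanned by the endpoints and the apex of the curve, and $A$ is the part of $U$ under the curve.

\begin{theorem}\label{thm2}
Let $\Omega$ have a self-similar boundary with $n-1<D<n$.
\begin{enumerate}
\item[(a)] If the numbers $\log r_i$ generate a dense subgroup of $\R$, there is $C>0$ such that
$N_V(\la)=c_n|\Omega|\la^n-C\la^D+o(\la^D)$.
\item[(b)] If they generate $a\mathbb Z$, there is a bounded $a$-periodic function $g$, with positive mean and with one-sided limits at every point, such that
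\[
N_V(\la)=c_n|\Omega|\la^n-\big(g(\log\la)+o(1)\big)\la^D
\]
as $\la\to\infty$ with $\log\la$ modulo $a$ in any compact set of continuity points of $g$.
\end{enumerate}
\end{theorem}

The function $g$ has at most countably many jumps. Jumps do occur, for instance for the union of the squares removed in constructing the Sierpi\'nski carpet. For the classical Koch snowflake we do not decide whether $g$ is continuous, or whether it is nonconstant.

\begin{theorem}\label{thm3}
Let $T$ be a hyperbolic polynomial with connected Julia set $J$, not conjugate to a power of $z$. Let $\Omega$ be the interior of its filled Julia set and $D=\dim_HJ$. Then there is $C>0$ such that
\[
N_V(\la)=\frac{|\Omega|}{4\pi}\la^2-C\la^D+o(\la^D).
\]
\end{theorem}

The last application is the modified Weyl--Berry conjecture itself. A domain has \emph{continuous boundary} if near each boundary point, in suitable Cartesian coordinates, it is the region under the graph of a continuous function. Let $\xi(z)=\frac12z(z-1)\pi^{-z/2}\Gamma(z/2)\zeta(z)$ be Riemann's function.

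\begin{theorem}\label{thm4}
Let $\Omega\subset\R^2$ be a bounded domain with continuous boundary, and suppose that $s^{D-2}\cV(s)\to\cM<\infty$ for some $D\in(1,2)$. Then
\[
N_V(\la)=\frac{|\Omega|}{4\pi}\la^2-\frac{2^{D-3}\,\xi(D-1)}{\pi^{D/2}\,\Gamma(1+D/2)}\,\cM\,\la^D+o(\la^D).
\]
\end{theorem}

As $D\to1$ the constant tends to $1/4\pi$, which is the constant in \eqref{ivrii}. We do not treat the endpoint $D=n-1$ or the Neumann condition.

The difficulty in Theorem \ref{thm1} is that the Weyl remainder is not monotone, so Karamata's theorem does not apply to it. We show that it nevertheless cannot decrease quickly (Proposition \ref{key}). This is a Tauberian condition of the classical slowly decreasing type. To prove it we refine Dirichlet--Neumann bracketing in two ways. First, we cut along a stopping-time decomposition, in the style of David--Semmes \cite{DS}, rather than a Whitney decomposition. Cubes are classified by a local ground state energy, as in the discreteness criteria of Kondratiev--Maz'ya--Shubin \cite{KMS}. Second, we show that the two boundary conditions on a cut give almost the same count after a small shift of the frequency. This uses the iteration of Poincar\'e and Caccioppoli inequalities from low-rank approximation theory; see Bebendorf--Hackbusch \cite{BH}.

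\subsection{Paper structure}
Section 2 derives Theorem \ref{thm1} from three estimates, on thick cubes, on cuts and on thin regions. Section 3 proves the first two and Section 4 the third. Section 5 contains the proofs of Theorems \ref{thm2}--\ref{thm4}.

\subsection{Notations}
We write $X\ls Y$ for $X\le CY$, and $X\approx Y$ if also $Y\ls X$. In Section 2.2 and Sections 3 and 4 the constants depend only on $n$ and a parameter $\gamma$. Elsewhere they may depend on $\Omega$, $V$ and $\varphi$. Functions are real valued and are extended by zero outside $\Omega$. We write $\|u\|_G$ for the $L^2(G)$ norm.

\section{Main argument}
Let $R(\la)=N(\la)-c_n|\Omega|\la^n$. Fix $\gamma\in(0,1)$ and put
\[
\alpha=\frac{1-\gamma}2,\qquad m(\la)=\la^n\sup_{s\ge1/\la}(\la s)^{-\gamma}B(s).
\]

\begin{prop}\label{key}
There is $C=C(n,\gamma)$ such that for all $\la>0$ and $0<t\le\frac12$,
\begin{equation}\label{keyest}
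|R(\la)|\le Cm(\la),\qquad R((1+t)\la)-R(\la)\ge-Ct^\alpha m(\la).
\end{equation}
\end{prop}

\subsection{From the heat trace to the counting function}
We first remove $V_1$.

\begin{lemma}\label{pot}
For large $\la$ we have
\[
N(\la-2)-C\la^{n-1}\le N_V(\la)\le N(\la+2)+C\la^{n-1}.
\]
\end{lemma}

\begin{proof}
Let $\Pi$ be the spectral projection of $H$ for $[0,4\la^2]$. By \eqref{dom}, $\Pi(x,x)\ls\la^n$. So the form $\int|V_1|u^2$ has trace $O(\la^n)$ on the range of $\Pi$. Hence it is at most $\la\|u\|^2$ on a subspace $E$ of that range, of codimension $O(\la^{n-1})$. The form of $H_V$ is at most $\la^2\|u\|^2$ on those $u\in E$ with $H$-spectrum in $[0,(\la-2)^2]$. This gives the lower bound.

For the upper bound, let $u=u'+u''$, where $u'=\Pi u$ lies in $E$ and has $H$-spectrum above $(\la+2)^2$. Then
\[
\int V_1^-u^2\le2\la\|u'\|^2+\tfrac14\cE(u'')+C\|u''\|^2 .
\]
So the form of $H_V$ is at least $((\la+2)^2-2\la)\|u'\|^2+(3\la^2-C)\|u''\|^2$. This exceeds $\la^2\|u\|^2$ if $u\neq0$. These $u$ form a subspace of codimension at most $N(\la+2)+C\la^{n-1}$.
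\end{proof}

Since $\la^{n-1}=o(\varphi(\la))$, it is enough to prove our theorems for $N$. Set $R_\tau(\la)=R(\tau\la)/\varphi(\tau)$. The identity $c_n\Gamma(1+n/2)=(4\pi)^{-n/2}$ and \eqref{defB} give
\begin{equation}\label{laplace}
\frac{\tau^nB(s/\tau)}{\varphi(\tau)}=-(4\pi s^2)^{n/2}\int_0^\infty 2s^2\la e^{-s^2\la^2}R_\tau(\la)\,d\la .
\end{equation}
We use Potter's bound \cite[Theorem 1.5.6]{BGT}: for each $\delta>0$ we have $\varphi(\tau\la)/\varphi(\tau)\ls\max\{\la^{D+\delta},\la^{D-\delta}\}$ when $\tau$ and $\tau\la$ are large. In particular, $R=O(\varphi)$ implies that, for large $\tau$,
\begin{equation}\label{poly}
|R_\tau(\la)|\ls(1+\la)^{n+1},\qquad \la>0 .
\end{equation}

\begin{lemma}\label{taub}
Suppose that $B(s)=O(s^n\varphi(1/s))$. Then $R=O(\varphi)$. Suppose also that $\tau_j\to\infty$ and that $b(s)=\lim_j\tau_j^nB(s/\tau_j)/\varphi(\tau_j)$ exists for every $s>0$. Then there is a unique polynomially bounded, right-continuous function $\rho$ on $(0,\infty)$ with
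\begin{equation}\label{limit}
b(s)=-(4\pi s^2)^{n/2}\int_0^\infty2s^2\la e^{-s^2\la^2}\rho(\la)\,d\la .
\end{equation}
It has left limits, and whenever $\la_j\to\la>0$,
\begin{equation}\label{sand}
\rho(\la-)\le\liminf_jR_{\tau_j}(\la_j)\le\limsup_jR_{\tau_j}(\la_j)\le\rho(\la+).
\end{equation}
\end{lemma}

\begin{proof}
Choose $\gamma\in(n-D,1)$. Potter's bound gives $m(\la)\ls\varphi(\la)$ for large $\la$. By Proposition \ref{key} we get $R=O(\varphi)$, hence \eqref{poly}. We also get, on each compact interval $I\subset(0,\infty)$ and for large $\tau$,
\begin{equation}\label{slow}
R_\tau(\la')-R_\tau(\la)\ge-C_I(\la'-\la)^\alpha,\qquad \la<\la',\quad \la,\la'\in I .
\end{equation}

By \eqref{poly}, every subsequence of $R_{\tau_j}$ has a further subsequence that converges weak-$*$ on bounded intervals. By \eqref{laplace}, its limit $\rho$ satisfies \eqref{limit}. The Laplace transform is injective, so $\rho$ is unique almost everywhere and the whole sequence converges.

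The inequality \eqref{slow} holds for $\rho$ at pairs of Lebesgue points. It implies that $\rho$, restricted to these points, has one-sided limits everywhere, and we take the right-continuous representative. Finally, for small $h>0$, \eqref{slow} gives
\[
\limsup_jR_{\tau_j}(\la_j)\le\frac1h\int_{\la+h}^{\la+2h}\rho+Ch^\alpha .
\]
Let $h\to0$. The lower bound in \eqref{sand} follows in the same way from the interval $[\la-2h,\la-h]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The ``only if'' statements follow from \eqref{laplace} with $s=1$, \eqref{poly} and dominated convergence. The ``if'' in (a) is part of Lemma \ref{taub}. For (b), take any sequence $\tau_j\to\infty$. Then $b(s)=Ms^{n-D}$, so
\[
\rho(\la)=-\frac{M\la^D}{(4\pi)^{n/2}\Gamma(1+D/2)} .
\]
Now apply \eqref{sand} with $\la_j=1$.
\end{proof}

\subsection{Reduction to three estimates}
It remains to prove Proposition \ref{key}. After dilating $\Omega$ and $V_0$ we may assume that $\la=1$. Write $m=m(1)$, so that
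\begin{equation}\label{Bm}
B(s)\le ms^\gamma,\qquad s\ge1 .
\end{equation}
Put $\eps=\alpha/2$ and $\theta=2^{-n}(1-2^{-\eps/2})^2$.

Unless we call it small, a \emph{cube} is a closed dyadic cube $Q$ of side $\ell(Q)\ge1$. A \emph{region} $G$ is the interior of a union of unit cubes, and $|\partial G|$ is the area of its boundary. Let $\cE_G$ be the form $\cE$ with integration over $G$. Its closure on $C_0^\infty(\Omega\cap G)$ defines an operator $H_G^-$ on $L^2(\Omega\cap G)$. Its closure on the restrictions to $G$ of $C_0^\infty(\Omega)$ defines $H_G^+$. These carry the Dirichlet and the Neumann condition on $\Omega\cap\partial G$, and both keep the Dirichlet condition on $\partial\Omega$. Let $N_G^\pm(\mu)$ count their eigenvalues $\le\mu^2$. If finitely many disjoint regions $G_j$ cover $\R^n$ up to a null set, then
\begin{equation}\label{brack}
\sum_jN^-_{G_j}\le N\le\sum_jN^+_{G_j}.
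\end{equation}

On a small cube $q$ of side $h$ we have $\|u\|_q\ls h\|\nabla u\|_q$, provided that $u$ has mean zero on $q$ or that $|q\cap\Omega|\le|q|/2$. Taking $h$ small, we see that $H_G^\pm$ has discrete spectrum and that
\begin{equation}\label{crude}
N_G^-(\mu)\le N^+_G(\mu)\ls|G\cap\Omega|,\qquad \mu\le2 .
\end{equation}

For a cube $Q$ let
\[
\kappa(Q)=\inf\big\{\cE_Q(u)/\|u\|_Q^2:\ u\in C_0^\infty(\Omega),\ u|_Q\ne0\big\}\in[0,\infty].
\]
We call $Q$ \emph{thick} if $\kappa(Q)\ge\theta\,\ell(Q)^{-2}$, and \emph{thin} otherwise. Call $u$ \emph{normalized on} $Q$ if $\|u\|_Q^2=|Q|$ and its mean $\bar u$ over $Q$ is nonnegative. In that case Poincar\'e's inequality gives
\begin{equation}\label{poin}
\|u-1\|_Q^2=2|Q|(1-\bar u)\le2\|u-\bar u\|_Q^2\le\ell(Q)^2\cE_Q(u).
\end{equation}
Consequently
\begin{equation}\label{vol}
|Q\setminus\Omega|\le\ell(Q)^2\kappa(Q)|Q| .
\end{equation}
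So a thin cube has $|Q\cap\Omega|\ge|Q|/2$, and all sufficiently large cubes are thick.

A \emph{root} is a thin cube whose dyadic parent is thick. There are finitely many roots. For a root $Q$, let $\cS(Q)$ be the family of maximal thick cubes contained in $Q$. Let $G_Q$ be the region formed by the unit cubes of $Q$ that lie in no member of $\cS(Q)$. Each thin unit cube belongs to exactly one $G_Q$, namely the one for the smallest root containing it.

\begin{prop}[Thick cubes]\label{thick}
For each dyadic $s\ge1$,
\[
\sum_{Q\ {\rm thick},\ \ell(Q)=s}|Q\cap\Omega|\ls B(s).
\]
\end{prop}

\begin{prop}[Cuts]\label{cut}
For every region $G$, $\frac14\le\mu\le2$ and $0<t\le\frac12$,
\[
N_G^+(\mu)\le N_G^-(\mu+t)+C|\partial G|\log^{n+1}(1/t).
\]
\end{prop}

\begin{prop}[Thin regions]\label{thin}
Let $Q$ be a root of side $s$. Then $|\partial G_Q|\ls s^{n-1+\eps}$, and for $1\le\mu\le2$,
\[
N^\pm_{G_Q}(\mu)=c_n|G_Q\cap\Omega|\mu^n+O(s^{n-1+2\eps}).
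\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{key}]
A root of side $s$ has $|Q\cap\Omega|\ge s^n/2$ and a thick parent. By Proposition \ref{thick} and \eqref{Bm}, there are $O(ms^{\gamma-n})$ such roots.

Fix $L\ge1$. Let $X$ be the region formed by the unit cubes that lie in no $G_Q$ with $\ell(Q)\ge L$. Each of these unit cubes is thick or lies in a root of side less than $L$. In either case it lies in a thick cube of side less than $2L$. Summing over dyadic $s$, we obtain
\begin{equation}\label{X}
|X\cap\Omega|\ls m\sum_{1\le s<2L}s^\gamma\ls mL^\gamma,\qquad
|\partial X|\ls m\sum_{s\ge L}s^{\gamma-1+\eps}\ls mL^{-\alpha-\eps}.
\end{equation}
The errors in Proposition \ref{thin}, summed over the roots with $\ell(Q)\ge L$, are $O(mL^{-\alpha})$. So \eqref{brack} gives, for $1\le\mu\le2$,
\begin{equation}\label{two}
N_X^-(\mu)-CmL^{-\alpha}\le R(\mu)+c_n|X\cap\Omega|\mu^n\le N_X^+(\mu)+CmL^{-\alpha}.
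\end{equation}

With $L=1$, \eqref{crude}, \eqref{X} and \eqref{two} give $|R(1)|\ls m$. With $L=1/t$ we use the left side of \eqref{two} at $\mu=1+t$ and the right side at $\mu=1$. This gives
\[
R(1+t)-R(1)\ge N_X^-(1+t)-N_X^+(1)-Cm\,(t^{1-\gamma}+t^\alpha).
\]
By Proposition \ref{cut} and \eqref{X},
\[
N_X^+(1)-N_X^-(1+t)\ls mt^{\alpha+\eps}\log^{n+1}(1/t)\ls mt^\alpha .
\]
Since $t^{1-\gamma}\le t^\alpha$, this proves \eqref{keyest}.
\end{proof}

\section{Proof of the thick-cube and cutting estimates}

\subsection{Thick cubes}
By \eqref{defB}, it suffices to show that
\[
p_{s^2}(x,x)\le(1-c)\,p^0_{s^2}(x,x)
\]
for almost every $x\in Q\cap\Omega$, whenever $Q$ is thick of side $s$. By scaling we may take $s=1$.

For almost every $x$, the function $f(t)=p_t(x,x)$ is a sum of decaying exponentials with nonnegative coefficients. So it is convex, and $f\le f_0$, where $f_0(t)=(4\pi t)^{-n/2}$. The function $u=p_{1/2}(x,\cdot)$ lies in the form domain of $H$, and $0\le u\le u_0=p^0_{1/2}(x,\cdot)$. Moreover
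\[
\|u\|^2=f(1),\quad\cE(u)=-f'(1),\quad\|u_0\|^2=f_0(1),\quad\|\nabla u_0\|^2=-f_0'(1).
\]

Suppose that $f(1)\ge f_0(1)-\delta$, with $\delta>0$ small. Then
\[
\|u_0-u\|^2\le\|u_0\|^2-\|u\|^2\le\delta .
\]
By convexity, with $h=\sqrt\delta$,
\[
\cE(u)\le\frac{f(1-h)-f(1)}h\le\frac{f_0(1-h)-f_0(1)+\delta}h\le\|\nabla u_0\|^2+C\sqrt\delta .
\]
Therefore
\[
\|\nabla(u-u_0)\|^2+\int V_0u^2=\cE(u)-\|\nabla u_0\|^2+2\langle u-u_0,\Delta u_0\rangle\ls\sqrt\delta .
\]

Since $x\in Q$, the functions $u_0$, $1/u_0$ and $\nabla u_0$ are bounded on $Q$ by constants depending only on $n$. On $Q$ the quotient $v=u/u_0$ agrees with an element of the form domain, and it satisfies $\|v-1\|_Q^2+\cE_Q(v)\ls\sqrt\delta$. Hence $\kappa(Q)\ls\sqrt\delta$. If $\delta$ is a small multiple of $\theta^2$, this contradicts the thickness of $Q$. Proposition \ref{thick} follows. \qed

\subsection{Cuts}
For $u$ in the domain of $H_G^\pm$ and a bounded Lipschitz function $w$, we have the identity
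\begin{equation}\label{ims}
\cE_G(wu)=\langle w^2u,H_G^\pm u\rangle+\int_G|\nabla w|^2u^2 .
\end{equation}

We may assume that $0<|\partial G|<\infty$. Let $d(x)$ be the distance from $x$ to $\partial G$ in the maximum norm, and let $U_l=\{x\in G:d(x)<l\}$ for $l=1,2,\dots$. Up to a null set, $U_l$ is a union of $O(l^n|\partial G|)$ unit cubes. Divide these into small cubes of side $\frac14$.

Let $E$ be the spectral subspace of $H_G^+$ for $[0,\mu^2]$. For $u\in E$ put $u_p=9^{-p}(H_G^+)^pu$, so that $\|u_p\|\le\|u\|$. Fix an integer $k\ge1$. Let $E'$ consist of those $u\in E$ for which $u_0,\dots,u_k$ have mean zero on every small cube in $U_k$. Then
\begin{equation}\label{codim}
\dim E-\dim E'\ls k^{n+1}|\partial G| .
\end{equation}

Let $u\in E'$ and $a_l=\max_{p\le l}\|u_p\|_{U_l}$. Apply \eqref{ims} to $u_p$ with $w=\min\{1,(l+1-d)_+\}$. For $p\le l\le k$ we get
\[
\|\nabla u_p\|^2_{U_l}\le9\|u_p\|_{U_{l+1}}\|u_{p+1}\|_{U_{l+1}}+\|u_p\|_{U_{l+1}}^2\le10\,a_{l+1}^2 .
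\]
Poincar\'e's inequality on the small cubes gives $\|u_p\|_{U_l}\le\frac1{4\pi}\|\nabla u_p\|_{U_l}$. Hence $a_l\le\frac12a_{l+1}$ for $l\le k$, and so $a_1\le2^{-k}\|u\|$.

Now take $w=\min\{1,(2d-1)_+\}$. It vanishes near $\partial G$ and equals $1$ on $G\setminus U_1$. So $wu$ lies in the form domain of $H_G^-$, and by \eqref{ims},
\[
\cE_G(wu)\le\mu^2\|u\|^2+13a_1^2,\qquad\|wu\|^2\ge\|u\|^2-a_1^2 .
\]
Choose $k\approx\log(1/t)$ so that $4^{-k}$ is at most a small multiple of $t$. Then $u\mapsto wu$ is injective on $E'$ and $\cE_G(wu)\le(\mu+t)^2\|wu\|^2$. Thus $N_G^-(\mu+t)\ge\dim E'$, and \eqref{codim} gives Proposition \ref{cut}. \qed

\section{Proof of the thin-region estimate}
Fix a root $Q$ of side $s$. Write $G=G_Q$, $\cS=\cS(Q)$ and $t=1/(4s)$.

\subsection{The size of the stopping cubes}
Let $P$ be a thin cube of side at least $2$, and let $P'$ range over its children. Suppose that $u$ is normalized on $P$ and that $\cE_P(u)<\theta\ell(P)^{-2}|P|$. By \eqref{poin} and the choice of $\theta$,
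\[
\|u\|_{P'}\ge|P'|^{1/2}-(\theta|P|)^{1/2}=2^{-\eps/2}|P'|^{1/2}.
\]
We also have $\cE_P(u)\ge\sum_{P'}\kappa(P')\|u\|_{P'}^2$. Letting $u$ approach the infimum gives
\[
\sum_{P'}\kappa(P')|P'|\le2^\eps\kappa(P)|P| .
\]
Iterate this from $Q$, stopping at thick cubes and at unit cubes. There are at most $\log_2s$ generations, so
\begin{equation}\label{pack}
\sum_{P\in\cS}\kappa(P)|P|+\sum_{q}\kappa(q)\le s^\eps\kappa(Q)|Q|\le s^{n-2+\eps},
\end{equation}
where $q$ runs over the unit cubes of $G$. For $P\in\cS$ we have $\kappa(P)|P|\ge\theta\ell(P)^{n-2}$ and $\ell(P)\le s$. Together with \eqref{vol}, this gives
\begin{equation}\label{area}
\sum_{P\in\cS}\ell(P)^{n-1}\ls s^{n-1+\eps},\qquad|\partial G|\ls s^{n-1+\eps},\qquad|G\setminus\Omega|\le s^{n-2+\eps}.
\end{equation}

\subsection{The free problem}
For a region contained in $Q$, let $F^\pm$ denote the counting functions $N^\pm$ with $V_0=0$ and with $\Omega$ replaced by a ball containing $Q$. For a cube $P\subset Q$, counting lattice points gives
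\[
F_P^\pm(\mu)=c_n|P|\mu^n+O(\ell(P)^{n-1}),\qquad \mu\le3 .
\]
Bracketing in $Q$ gives
\[
F_G^-\le F_Q^--\sum_{P\in\cS}F_P^-,\qquad F_G^+\ge F_Q^--\sum_{P\in\cS}F_P^+ .
\]
By \eqref{area}, both right sides equal $c_n|G|\mu^n+O(s^{n-1+\eps})$ for $\mu\le3$. Proposition \ref{cut}, applied to the free problem with $t=1/(4s)$, supplies the two opposite inequalities. Hence
\begin{equation}\label{free}
F_G^\pm(\mu)=c_n|G|\mu^n+O(s^{n-1+2\eps}),\qquad\tfrac12\le\mu\le2 .
\end{equation}

Clearly $N_G^-\le N_G^+\le F_G^+$. In view of \eqref{area} and \eqref{free}, Proposition \ref{thin} will follow from
\begin{equation}\label{lower}
N_G^-(\mu)\ge F_G^-(\mu-t)-Cs^{n-1+\eps},\qquad1\le\mu\le2 .
\end{equation}

\subsection{Restoring the boundary and the potential}
For each unit cube $q$ of $G$, choose $u_q\in C_0^\infty(\Omega)$ normalized on $q$ with
\[
\cE_q(u_q)\le k_q:=\kappa(q)+s^{-2}.
\]
By \eqref{pack}, $\sum_qk_q\ls s^{n-2+\eps}$. On $q$ set $v_q=\min\{1,(1-2u_q)_+\}$. This function vanishes where $u_q\ge\frac12$, so \eqref{poin} gives
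\begin{equation}\label{vq}
\int|\nabla v_q|^2+|\{v_q\ne0\}|\ls k_q .
\end{equation}
Extend $v_q$ by even reflections to the concentric cube of side $3$. Then multiply it by a fixed Lipschitz cutoff, with values in $[0,1]$, that equals $1$ on $q$ and is supported in that larger cube. The bound \eqref{vq} remains true on $\R^n$.

Let $w=1-\max_qv_q$. Then $w$ is Lipschitz, $0\le w\le1$, and $w\le2|u_q|$ on each $q$. So on $\overline G$ it vanishes outside a compact subset of $\Omega$, and
\begin{equation}\label{w}
\int_G|\nabla w|^2+V_0w^2+(1-w^2)\ls\sum_qk_q\ls s^{n-2+\eps}.
\end{equation}

Let $E$ be the span of the eigenfunctions $e_j$ of the free Dirichlet Laplacian on $G$ with eigenvalue at most $(\mu-t)^2$. For an orthonormal choice, \eqref{dom} gives $\sum_je_j(x)^2\ls1$. If $u\in E$, then $u$ is a limit in $H_0^1(G)$ of uniformly bounded test functions. Since $V_0w^2\in L^1(G)$, it follows that $wu$ lies in the form domain of $H_G^-$. The identity \eqref{ims} for the free Laplacian gives
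\begin{align*}
\cE_G(wu)-\mu^2\|wu\|^2&=\langle w^2u,(-\Delta-\mu^2)u\rangle+\int_G(|\nabla w|^2+V_0w^2)u^2\\
&\le-t\|u\|^2+\mathfrak b(u),
\end{align*}
where
\[
\mathfrak b(u)=\int_G(|\nabla w|^2+V_0w^2)u^2+(1-w^2)\big(u^2+|(\Delta+\mu^2)u|^2\big).
\]

By \eqref{w}, the nonnegative form $\mathfrak b$ has trace $O(s^{n-2+\eps})$ on $E$. So $\mathfrak b(u)\le\frac t2\|u\|^2$ on a subspace of $E$ of codimension $O(s^{n-1+\eps})$. On that subspace $\cE_G(wu)-\mu^2\|wu\|^2<0$ for $u\ne0$. In particular $u\mapsto wu$ is injective there. This proves \eqref{lower} and Proposition \ref{thin}. \qed

\section{Proof of the applications}
Here $V_0=0$, so $B$ is given by \eqref{loop}. Recall that $\diam\beta$ has Gaussian tails.

\subsection{Self-similar boundaries}
We use a renewal equation, as was done for the heat content in \cite{FLV,vdB}. Define
\begin{align*}
\phi(s)&=\E\,|\{x\in A:\ x+s\beta\subset U,\ x+s\beta\not\subset A\}|,\\
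\chi(s)&=\E\,|\{x\in\R^n:\ x+s\beta\text{ meets both }K\text{ and }U^c\}| .
\end{align*}
The function $\phi$ is bounded. It is continuous, because $(4\pi s^2)^{-n/2}\phi(s)$ is the integral over $A$ of the difference of the diagonal heat kernels of $U$ and $A$. It is also positive. Indeed, a ball in $U$ centred on $K$ meets $A$. It meets $K$ in a set of positive $\mathcal H^D$ measure \cite{Hut}, and this set is nonpolar since $D>n-2$.

We claim that for some $D'<D$,
\begin{equation}\label{chi}
\chi(s)\ls s^{n-D'},\qquad s\le1 .
\end{equation}
Since $U\cap K\ne\emptyset$, there is a word $w$ with $S_wK\subset U$. Let $K'$ be the attractor of the maps $S_v$, where $v\ne w$ has the same length as $w$. Its similarity dimension $D'$ is less than $D$, and its $r$-neighbourhood has measure $O(r^{n-D'}+r^n)$.

Split an address of $y\in K$ into blocks of the length of $w$. If $w$ never occurs, then $y\in K'$. If it first occurs after a prefix with contraction ratio $r$, then $\dist(y,K')\ls r\ls\dist(y,U^c)$. So every $x$ counted in $\chi(s)$ is within $Cs\diam\beta$ of $K'$. This proves \eqref{chi}.

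The law of $\beta$ is invariant under orthogonal maps. Hence the loops contained in $S_iU$ contribute exactly $r_i^n\phi(s/r_i)$ to $\phi(s)$. Any other loop counted in $\phi(s)$ meets, for some $i$, both $S_iK$ and the complement of $S_iU$. Thus
\[
0\le\psi(s):=\phi(s)-\sum_ir_i^n\phi(s/r_i)\le\sum_ir_i^n\chi(s/r_i).
\]
In the same way, if $\rho_l$ is the ratio of $T_l$,
\begin{equation}\label{Bphi}
B(s)=\sum_l\rho_l^n\phi(s/\rho_l)+O(s^{n-D'}).
\end{equation}

Put $Z(u)=e^{(n-D)u}\phi(e^{-u})$ and $z(u)=e^{(n-D)u}\psi(e^{-u})$. Then
\[
Z(u)=\sum_ir_i^DZ(u+\log r_i)+z(u),\qquad Z(-\infty)=0 .
\]
Here $z\ge0$ is continuous and $O(e^{-c|u|})$. It is not identically zero, because $Z>0$. We apply the renewal theorem \cite[Chapter XI]{Fel}, in its form on the whole line \cite{LV}. In case (a), $Z(u)$ converges as $u\to\infty$ to
\[
\Big(\sum_ir_i^D\log(1/r_i)\Big)^{-1}\int_\R z>0 .
\]
In case (b), $Z(u)$ differs by $o(1)$ from a continuous $a$-periodic function with this mean.

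Case (a) of Theorem \ref{thm2} now follows from \eqref{Bphi} and Theorem \ref{thm1}. In case (b), \eqref{Bphi} gives $B(s)=s^{n-D}(P(\log s)+o(1))$, where $P$ is continuous and $a$-periodic with positive mean. Apply Lemma \ref{taub} with $\varphi(\la)=\la^D$ and $\tau_j=e^{ja}$, so that $b(s)=s^{n-D}P(\log s)$. Uniqueness gives $\rho(e^a\la)=e^{aD}\rho(\la)$. Thus $\rho(\la)=-\la^Dg(\log\la)$ with $g$ periodic. Averaging \eqref{limit} over a period shows that the mean of $P$ is $(4\pi)^{n/2}\Gamma(1+D/2)$ times that of $g$. The asymptotic formula follows from \eqref{sand} and Lemma \ref{pot}. \qed

\subsection{Julia sets}
We use the following known facts.
\begin{enumerate}
\item We have $\partial\Omega=J$, and $1<D<2$ by Zdunik \cite{Zdu} and hyperbolicity. The measure $\nu=\mathcal H^D|_J$ is Ahlfors $D$-regular, and $|(T^j)'|$ grows exponentially on $J$. All inverse branches of the $T^j$ are univalent on discs of a fixed radius centred on $J$. See \cite{PU}. By bounded distortion, $\cV(s)\approx s^{2-D}$ for $s\le1$.
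\item The numbers $\log|(T^j)'(y)|$, for $T^jy=y\in J$, lie in no discrete subgroup of $\R$. This follows from the prime orbit theorem of Oh--Winter \cite{OW}.
\item Let $n_z(a)=\#\{(j,y):j\ge0,\ T^jy=z,\ |(T^j)'(y)|\le a\}$. By (2) and Lalley's renewal theorem \cite[Theorem 1]{Lal}, applied through a Markov partition, $a^{-D}n_z(a)$ converges boundedly as $a\to\infty$, for $\nu$-almost every $z$.
\end{enumerate}

We also need that
\begin{equation}\label{beur}
\PP\big(0<\dist(x+\beta,Y)\le\delta\big)\to0\qquad\text{as }\delta\to0,
\end{equation}
uniformly in $x$ and in continua $Y\subset\R^2$ of diameter at least $1$. To see this, we may assume by time reversal that the loop comes within $\delta$ of $Y$ before time $\frac12$. Up to time $\frac23$ its law has bounded density with respect to Brownian motion. Now apply the strong Markov property and Beurling's projection theorem.

Let $h(x,s)=\PP((x+s\beta)\cap J\ne\emptyset)$ and $d(x)=\dist(x,J)$, so that $B(s)=\int_\Omega h(x,s)\,dx$. If $d(x)\le s$ and $s$ is small, the loop surrounds the disc of radius $s$ about $x$, without surrounding $J$, with probability bounded below. So $B(s)\gtrsim s^{2-D}$. By Theorem \ref{thm1}, it remains to show that $s^{D-2}B(s)$ has a finite limit.

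Let $\eta$ be a nonincreasing Lipschitz function with $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$. Fix $\Lambda\ge1$. For $y\in J$ and $s\le1/\Lambda$ define
\[
\Psi(y,s)=s^{D-2}\int_\Omega h(x,s)\,\eta\Big(\frac{d(x)}{\Lambda s}\Big)\frac{\eta(|x-y|/4\Lambda s)}{\int_J\eta(|x-y'|/4\Lambda s)\,d\nu(y')}\,dx .
\]
By (1), $\Psi$ is bounded for fixed $\Lambda$, and it is continuous in $s$. Since $h(x,s)\ls e^{-cd(x)^2/s^2}$,
\begin{equation}\label{Psi}
s^{D-2}B(s)=\int_J\Psi(y,s)\,d\nu(y)+O(e^{-\Lambda}).
\end{equation}

The definition of $\Psi$ is invariant under similarities. Suppose that $r=s|(T^j)'(y)|\approx\delta$, with $\delta$ small. By Koebe's theorem, $T^j$ maps the disc of radius $\delta^{-1/4}s$ about $y$ by a map that, after rescaling by $s$ and $r$, is $O(\delta^{1/2})$-close in $C^1$ to an isometry. It preserves $\Omega$ and $J$, and it multiplies $\nu$ by $|(T^j)'|^D$. By \eqref{beur} and the Gaussian tail of $\diam\beta$, it changes $h$ by a quantity that tends to zero with $\delta$. Hence
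\begin{equation}\label{near}
|\Psi(y,s)-\Psi(T^jy,r)|\le\sigma(\delta),
\end{equation}
where $\sigma(\delta)\to0$ as $\delta\to0$, for fixed $\Lambda$.

Put $\omega(z,r)=\eta(r/\delta)-\eta(r|T'(z)|/\delta)$ for $z\in J$. This vanishes unless $r\approx\delta$. For $s\le\delta$ the sum $\sum_{j\ge0}\omega(T^jy,s|(T^j)'(y)|)$ telescopes to $1$, and it has $O(1)$ nonzero terms. Insert this sum in \eqref{Psi}, use \eqref{near}, and change variables to $z=T^jy$. We obtain
\[
s^{D-2}B(s)=\int_J\int_0^\infty a^{-D}(\omega\Psi)(z,sa)\,dn_z(a)\,d\nu(z)+O(\sigma(\delta)+e^{-\Lambda}).
\]
By (3), the double integral converges as $s\to0$. So $s^{D-2}B(s)$ is bounded, and its upper and lower limits differ by $O(\sigma(\delta)+e^{-\Lambda})$. Letting $\delta\to0$ and then $\Lambda\to\infty$ proves Theorem \ref{thm3}. \qed

\subsection{Planar domains with continuous boundary}
Choose finitely many smooth functions $\chi_l\ge0$ whose sum is $1$ near $\partial\Omega$, each compactly supported in a box where $\Omega=\{(x,y):y<f(x)\}$ in suitable coordinates. Fix one of them, and for a compact set $Y\ni0$ put
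\[
v(Y)=\int_\Omega\chi_l(z)\,\mathbf 1_{\{z+Y\not\subset\Omega\}}\,dz .
\]

Suppose that $Y$ is connected and lies in the disc of radius $r$ about $0$. Let $I$ be its projection to the $x$-axis. For small $r$ and $z=(x,y)$ in the support of $\chi_l$, the condition $z+Y\not\subset\Omega$ says that
\[
y\ge\min_{(x',y')\in Y}\big(f(x+x')-y'\big).
\]
This minimum is within $r$ of $\min_{x+I}f$. Hence $v(Y)=v(I)+O(r)$.

Let $I_0$ be the translate of $I$ centred at $0$. The sets $\{z:z+I\subset\Omega\}$ and $\{z:z+I_0\subset\Omega\}$ are subsets of $\Omega$ that differ by a translation of length at most $r$. Since $\chi_l$ is Lipschitz, $v(I)=v(I_0)+O(r)$. The closed disc of radius $|I|/2$ about $0$ also has projection $I_0$. Therefore
\[
v(Y)=\int_\Omega\chi_l(z)\,\mathbf 1_{\{\dist(z,\partial\Omega)\le|I|/2\}}\,dz+O(r).
\]
This is trivially true when $r$ is not small.

Take $Y=s\beta$. In every Cartesian coordinate system, $|I|$ has the law of $s\varrho$, where $\varrho$ is the range of one coordinate of $\beta$. Taking expectations and summing over $l$ gives
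\[
B(s)=\E\,\cV(s\varrho/2)+O(s).
\]
Since $D>1$ and $\cV(r)\ls r^{2-D}$ for all $r>0$, dominated convergence yields
\[
s^{D-2}B(s)\to2^{D-2}\,\cM\,\E\varrho^{2-D}.
\]

If $\varrho_0$ is the range of the standard Brownian bridge, then $\E(\sqrt{2/\pi}\,\varrho_0)^z=2\xi(z)$; see \cite{BPY}. In our normalization $\varrho=\sqrt2\,\varrho_0$. Using $\xi(2-D)=\xi(D-1)$, we find that the Brownian content is
\[
M=2^{D-1}\pi^{1-D/2}\xi(D-1)\,\cM .
\]
Substituting this in \eqref{main} proves Theorem \ref{thm4}. \qed

\end{document}
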